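\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\partial}
\newcommand{\ul}{\underline}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}

\title{Wigner measures for the wave equation in convex and other domains of class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
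The high frequency energy of the wave equation in a bounded domain is shown to be a superposition of rays, for $C^1$ coefficients and all data of bounded energy. The rays may graze the boundary, glide along it, be reflected infinitely often, or branch. For the Dirichlet condition this holds in every convex $C^1$ domain, and in every $C^1$ domain whose normal has a modulus of continuity $o(1/\log\log(1/r))$. For the Neumann condition it holds in every $C^2$ domain, and it fails in a planar domain which is $C^{1,\alpha}$ for all $\alpha<2/3$.
\end{abstract}

\section{Introduction}

This paper deals with the limit $\ep\to0$ in the mixed problem
\begin{subequations}\label{ibvp}
\begin{gather}
Pu_\ep=\dd_t^2u_\ep-\dv(G(x)\nabla u_\ep)=0\text{ in }\R\times\Omega,\\
Bu_\ep=0\text{ on }\R\times\dd\Omega,\\
u_\ep|_{t=0}=u^I_\ep,\quad \dd_tu_\ep|_{t=0}=v^I_\ep .
\end{gather}
\end{subequations}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded $C^1$ domain with inward unit normal $\nu$. The matrix $G$ is real, symmetric, positive definite and $C^1$ on $\R^n$; we may take it constant outside a compact set. The boundary operator is $Bu=u$ (Dirichlet) or $Bu=\nu\cdot G\nabla u$ (Neumann). Let $A=-\dv G\nabla$ be the corresponding selfadjoint operator, with form domain $\mathcal V=H^1_0(\Omega)$ or $H^1(\Omega)$. Our standing assumption on the data is that
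\begin{equation}\label{H1}
(u^I_\ep,v^I_\ep)\text{ is bounded in }\mathcal V\times L^2(\Omega).\tag{H1}
\end{equation}

For $f_\ep$ bounded in $L^2(\Omega)$, with extension by zero $\ul f_\ep$, the Wigner transforms
\[
w_\ep[f_\ep](x,\xi)=(2\pi)^{-n}\int e^{-iy\cdot\xi}\,\ul f_\ep(x+\tfrac\ep2y)\,\ul f_\ep(x-\tfrac\ep2y)^*\,dy
\]
converge along a subsequence to a positive measure $w[f_\ep]$, see \cite{GMMP}. We want to compute the microlocal energy density
\[
\mathcal E(u_\ep(t))=\tfrac12w[\dd_tu_\ep(t)]+\tfrac12\tr w[G^{1/2}\nabla u_\ep(t)].
\]

Akian, Alexandre and Bougacha \cite{AAB} showed by summing Gaussian beams that $\mathcal E$ is transported by the broken bicharacteristic flow. In their theorem $G=c^2\mathrm{Id}$ and $\dd\Omega$ are smooth, all rays meet the boundary transversally, and reflections do not accumulate. The data are supported in a fixed compact subset of $\Omega$, are $\ep$-oscillatory, and put no mass on $\xi=0$.

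More is known by pseudodifferential methods. G\'erard and Leichtnam \cite{GL} found the transport equation at the boundary for the Euclidean Laplacian in $W^{2,\infty}$ domains. For propagation of measures in the smooth case, along the generalized flow of Melrose and Sj\"ostrand \cite{MS}, we refer to \cite{Le,BG,Mi,BL}. Burq \cite{Bu} lowered the regularity to $C^2$ coefficients and a $C^3$ boundary. The closest work to ours is that of Burq, Dehman and Le Rousseau \cite{BDL1,BDL2}, who treat the Dirichlet problem for a $C^1$ metric and a $C^2$ boundary. Rays are then not unique. They prove that the \emph{support} of the measure is a union of rays, and announce work on its transport when rays are unique. They leave open whether the measure itself is a superposition of rays \cite[\S1.1]{BDL2}, as it is in the absence of a boundary \cite{AC}. Ben Said \cite{BS} considers the condition $\dd_\nu u+i\dd_tu=0$ at the same regularity.

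All these results require a boundary of bounded curvature, although the law of reflection involves only $\nu$. We shall work under one of the following hypotheses.
\begin{itemize}
\item[(HD)] The condition is Dirichlet, and there is a nondecreasing $\omega\ge0$, with $\omega(r)\log\log(1/r)\to0$ as $r\to0$, such that
\[
\nu(x)\cdot(y-x)\ge-|y-x|\,\omega(|y-x|)\quad\text{for }x,y\in\dd\Omega .
\]
\item[(HN)] The condition is Neumann, and $\dd\Omega$ is $C^2$.
\end{itemize}
Every convex $C^1$ domain satisfies the inequality in (HD), with $\omega=0$. So does every domain of class $C^{1,\alpha}$ or $C^{1,\mathrm{Dini}}$, with a suitable $\omega$.

Since no curvature is available, we describe rays by a reaction measure, as is done in unilateral mechanics \cite{Sc}. Fix $T>0$, and put $I=(-T,T)$ and $h(x,\xi)=(G(x)\xi\cdot\xi)^{1/2}$.

\begin{definition}\label{ray}
A \emph{ray} is a right-continuous map $\gamma=(x,\xi):I\to\overline\Omega\times(\R^n\setminus0)$ along which $h$ has a constant value $\tau_\gamma$, and which satisfies in the sense of distributions
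\[
\dot x=\dd_\xi h(x,\xi),\qquad \dot\xi=-\dd_xh(x,\xi)+\nu(x)\Lambda
\]
for some finite measure $\Lambda\ge0$ carried by $\{t:x(t)\in\dd\Omega\}$. The set of rays is given the $\sigma$-algebra generated by the maps $e_t(\gamma)=\gamma(t)$.
\end{definition}

Rays are reflected specularly when they hit $\dd\Omega$ transversally. If $\dd\Omega$ is $C^2$, they are generalized bicharacteristics in the sense of \cite{MS,BDL2}; see Section \ref{appray}. We split the solution into the half-waves
\[
z^\pm_\ep(t)=\tfrac12\big(\dd_tu_\ep\mp i\sqrt A\,u_\ep\big)(t)=e^{\mp it\sqrt A}z^\pm_\ep(0).
\]

\begin{theorem}\label{main}
Assume \eqref{H1}, and either \textup{(HD)} or \textup{(HN)}. There are a subsequence and finite positive measures $\Pi^\pm$ on the set of rays with the following properties.
\begin{enumerate}
\item[(i)] For every $t\in I$ we have, in $\Omega\times(\R^n\setminus0)$,
\[
w[z^\pm_\ep(t)]=(e_{\pm t})_\#\Pi^\pm,\qquad \mathcal E(u_\ep(t))=(e_t)_\#\Pi^++(e_{-t})_\#\Pi^-.
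\]
\item[(ii)] The energy on $\dd\Omega$ is described as well: for real $\chi\in C_c^\infty(0,\infty)$ and $a\in C_c^\infty(I\times\R^{2n})$,
\[
\int_I\big\langle w_\ep[\chi(\ep\sqrt A)z^\pm_\ep(t)],a(t,\cdot)\big\rangle dt\longrightarrow
\iint_I\chi(\tau_\gamma)^2a(t,\gamma(\pm t))\,dt\,d\Pi^\pm(\gamma).
\]
\item[(iii)] If the data are supported in a fixed compact subset of $\Omega$, then $x(0)\in\Omega$ for $\Pi^\pm$-almost every ray. If moreover almost every point for $w[z_\ep^\pm(0)]$ with $\xi\neq0$ is the value at $t=0$ of only one ray $t\mapsto\varphi^t(x,\xi)$, then
\begin{equation}\label{flow}
\mathcal E(u_\ep(t))=\varphi^t_\#w[z_\ep^+(0)]+\varphi^{-t}_\#w[z_\ep^-(0)]\quad\text{in }\Omega\times(\R^n\setminus0).
\end{equation}
\end{enumerate}
\end{theorem}

Under the hypotheses of \cite{AAB} rays are unique, and $\sqrt A$ may be replaced by $c|D|$ in the initial measures (Lemma \ref{func}). Thus \eqref{flow} contains their theorem. Compared with \cite{BDL1,BDL2}, Theorem \ref{main} asks for almost one derivative less on a Dirichlet boundary, covers the Neumann condition, and describes the measure rather than its support. The superposition step, Proposition \ref{super}, applies to any positive solution of the G\'erard--Leichtnam equation. It answers the question of \cite{BDL2} for domains of $\R^n$.

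It is natural to ask whether the theorem holds in all $C^1$ domains for both boundary conditions. It does not.

\begin{theorem}\label{counter}
Let $G=\mathrm{Id}$. There is a domain $\Omega\subset\R^2$, of class $C^{1,\alpha}$ for all $\alpha<2/3$ and smooth except at one point $x_0\in\dd\Omega$, with the following property. Some sequence of Neumann solutions, of energy $1/2$, has all its energy concentrating at $x_0$, uniformly on bounded time intervals. Assertion \textup{(ii)} fails for this sequence.
\end{theorem}

In this domain Dirichlet waves obey geometrical optics and Neumann waves do not. Two cases are not settled here. We do not know whether the condition on $\omega$ can be removed from (HD); it is used only in Lemma \ref{carl}. Nor do we know the Neumann threshold, between $C^{1,2/3}$ and $C^2$.

No Gaussian beams are used. For the Dirichlet problem, the main point is that the mass within distance $R\ep$ of the boundary is, on average in time, at most $\ep e^{o(R)}$. This allows us to blow up the solution at the scale of the wavelength, where a $C^1$ boundary is flat. Section \ref{tools} proves this estimate, and a multiplier inequality for the Neumann problem. In Section \ref{meas} we derive the transport equation, decompose its solutions into rays by a theorem of Smirnov \cite{Sm}, and prove the two theorems. Auxiliary facts are gathered in the Appendix.

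We close with some notation. We write $D=-i\dd$ and $\Op(b)=b(x,\ep D)$, with the calculus recalled in Section \ref{appcalc}. The norm of $H^1_\ep$ is $\|v\|+\|\ep\nabla v\|$, where $\|\cdot\|$ is the $L^2$ norm. Constants in $\lesssim$ are independent of $\ep$, and the index $\ep$ is often dropped. We fix a smooth nonincreasing function $\kappa$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

\section{Tool-box and estimates near the boundary}\label{tools}

\subsection{Half-waves with bounded frequencies}\label{half}

Let $z^0$ be bounded in $L^2(\Omega)$, let $\chi\in C_c^\infty(0,\infty)$ be real, and put
\[
z(t)=e^{-it\sqrt A}\chi(\ep\sqrt A)z^0 .
\]
Then $Pz=0$, $Bz=0$, and each $(\ep\dd_t)^kz$ is bounded in $L^\infty(\R;H^1_\ep)$. We quantize the variable $\tau$ by $i\ep\dd_t$. The symbol of $\ep^2P$ is then $p=h^2-\tau^2$, with Hamilton field
\[
H_p=2\tau\dd_t+2G\xi\cdot\dd_x-\dd_x(G\xi\cdot\xi)\cdot\dd_\xi .
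\]
Let $\mu(dt,dx,d\tau,d\xi)$ be a space-time Wigner measure of $\ul z$. It is carried by $\{x\in\overline\Omega,\ \tau\in\supp\chi\}$. Set
\[
\fa(v,w)=\ep^2\iint_{\R\times\Omega}(G\nabla v\cdot\nabla\bar w-\dd_tv\,\dd_t\bar w).
\]
Let $Q=\Op(a)$, with $a$ smooth, compactly supported in $(t,x)$ and Schwartz in $(\tau,\xi)$. If the condition is Dirichlet, so that $\ul z\in H^1_{\rm loc}(\R^{1+n})$, or if $Q$ is cut off to $\Omega$, then
\begin{equation}\label{comm}
\fa(Q\ul z,z)\to\int pa\,d\mu,\qquad \frac i\ep\big(\fa(Q\ul z,z)-\fa(z,Q^*\ul z)\big)\to\int H_pa\,d\mu .
\end{equation}
Indeed, the spatial part of the second expression equals
\begin{equation}\label{comm2}
\langle G\Op(\dd_xa)z,\ep Dz\rangle+\langle\Op(\dd_xa)\cdot G\ep Dz,z\rangle+\langle\tfrac i\ep[G,Q]\ep Dz,\ep Dz\rangle,
\end{equation}
to which \eqref{calc} applies; the other terms are simpler. In particular,
\begin{equation}\label{interior}
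p\mu=0\text{ over }\Omega,\qquad \int H_pa\,d\mu=0\text{ for }a\in C^1_c\text{ supported over }\Omega .
\end{equation}

Near a boundary point we use a \emph{chart}: after a rigid motion, $\Omega$ is locally $\{r>0\}$, where $r=x_n-\phi(x')$, $\phi\in C^1_c(\R^{n-1})$ and $|\nabla\phi|\le1/2$. Put $N=\nabla r$ and $G_N=GN\cdot N$. For $x=(x',\phi(x'))$, let $\zeta_\pm(x',\tau,\xi')$ be the roots of
\[
L(\zeta)=p\big(x,\tau,(\xi',0)+\zeta N\big)=G_N(\zeta-\zeta_+)(\zeta-\zeta_-),
\]
and let $\xi^\pm=(\xi',0)+\zeta_\pm N$.

\subsection{The boundary layer for the Dirichlet condition}

In this subsection (HD) is assumed. We first recall the Rellich estimate:
\begin{equation}\label{rellich}
\ep^2P\ul z=-\ep g\,dS,\qquad \sup_s\|g\|_{L^2((s,s+1)\times\dd\Omega)}\lesssim1 .
\end{equation}
In a smooth domain $g=\ep\nu\cdot G\nabla z$. The bound comes from the multiplier $V\cdot\nabla$, where $V$ is smooth and $V\cdot\nu\ge1$ on the boundary, and its constant depends only on $G$, $V$ and the energy of $\ep z$. For a $C^1$ domain, take smooth domains $\Omega_k\uparrow\Omega$ whose boundaries converge in $C^1$; one field $V$ serves for all of them. For data in $C_c^\infty(\Omega)$, the solutions in $\Omega_k$ converge weakly to the solution $v$ in $\Omega$. Hence $|\langle P\ul v,\theta\rangle|^2$ is at most a constant times the energy of $v$ times $\|\theta\|^2_{L^2(\R\times\dd\Omega)}$, for test functions $\theta$ supported in a time interval of length $2$. This extends by density to all data of finite energy, and gives \eqref{rellich}.

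Let $\theta=\theta_0(t)\theta_1(x)$, with $\theta_0$ Schwartz and $\theta_1$ smooth and compactly supported in a chart. Put
\[
Z(t,x',y)=(\theta\ul z)(t,x',\phi(x')+\ep y),\qquad \tilde g(t,x')=|N|\,(\theta g)(t,x',\phi(x')),
\]
and $\mathcal D=(\ep D_{x'},D_y)$. Since $\|[\ep^2P,\theta]\ul z\|\lesssim\ep$, \eqref{rellich} becomes
\begin{equation}\label{flat}
\mathcal D\cdot\widetilde G(x',\ep y)\mathcal DZ+\ep^2\dd_t^2Z=-\tilde g\otimes\delta_0(y)+O_{L^2}(\ep^{1/2}).
\end{equation}
The matrix $\widetilde G$ is merely continuous, and $\widetilde G(x',0)(\xi',\zeta)\cdot(\xi',\zeta)-\tau^2=L(\zeta)$. The solution of $L(D_y)\Gamma=-\delta_0$ which vanishes for $y<0$ is
\[
\Gamma_y(x',\tau,\xi')=\frac{e^{i\zeta_+y}-e^{i\zeta_-y}}{iG_N(\zeta_+-\zeta_-)}\quad(y\ge0).
\]
It is continuous in $x'$ and smooth in $(\tau,\xi')$, also where the roots coincide.

\begin{lemma}\label{profile}
Let $K_\ep\ge1$, and suppose that $Z$ and $\mathcal DZ$ are $O(K_\ep)$ in $L^2(y<R)$ for each $R$. Let $q(x',\tau,\xi')$ be a compactly supported symbol, continuous in $x'$ and smooth in $(\tau,\xi')$. Then for each $y$
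\[
\Op(q)Z(y)=\Op(q\Gamma_y)\tilde g+o(K_\ep)\quad\text{in }L^2(dt\,dx').
\]
\end{lemma}

\begin{proof}
Given $f\in C_c^\infty(\R)$, solve $L(-D_y)F=f$ with $F=0$ for large $y$. Then $F(0)=-\int f\Gamma_y\,dy$. Apply $\Op(qF(y))$ to \eqref{flat} and integrate in $y$, letting the outer $\mathcal D$ act on the symbol. Only a bounded range of $y$ contributes. With an error $o(K_\ep)$, we may therefore replace $\widetilde G(x',\ep y)$ by $\widetilde G(x',0)$ and absorb this matrix in the symbol. A second integration by parts gives
\[
\int f(y)\Op(q)Z(y)\,dy=-\Op(qF(0))\tilde g+o(K_\ep).
\]
This is the claim averaged against $f$. Both $Z(y)/K_\ep$ and $\Op(q\Gamma_y)\tilde g$ are locally equicontinuous in $y$ with values in $L^2$, so the claim holds at each $y$.
\end{proof}

The next lemma is a Carleman estimate with a slightly convexified weight, a device familiar from unique continuation (see e.g.\ \cite{KT}).

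\begin{lemma}\label{carl}
Let $0<\beta\le1$ and $\tau_0>0$. There is $R$ such that the following holds for small $\ep$ and $|\tau|\le\tau_0$. If $v\in H^1_0(\Omega)$ is supported in $\supp\theta_1$ and $(\ep^2A-\tau^2)v=f\in L^2$, then
\[
\int_\Omega e^{-\beta r/\ep}(|v|^2+|\ep\nabla v|^2)\lesssim\int_{r<R\ep}|v|^2+\|f\|^2+\ep\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Dilate space by $1/\ep$. The operator becomes $-(\dv G\nabla+\tau^2)$, with $\nabla G=O(\ep)$. Lemma \ref{dist} provides a function $\rho$, smooth for $r>0$, with
\[
\rho/2\le r\le3\rho/2,\quad|\nabla\rho|\ge2/3,\quad|\dd^k\rho|\lesssim\rho^{1-k}\ (k\ge1),\quad \dd^2\rho\le\frac{C\omega(C\ep\rho)}{\rho}\,\mathrm{Id}.
\]
Let $Y=\log^2(1/\ep)$ and $\beta_1=\beta/14$. On $1\le\rho\le2Y$ define $\psi=-W(\rho)$ by $W(1)=0$ and
\[
W'=\beta_1\Big(1+\frac1\rho+\frac{\log(2Y/\rho)}{\log2Y}\Big),\qquad W''=-\beta_1\Theta,\quad\Theta=\frac1{\rho^2}+\frac1{\rho\log2Y}.
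\]
Thus $\beta_1\le W'\le3\beta_1$ and $\ep=o(\Theta)$. By (HD), $\omega(C\ep Y)\log2Y\to0$. Consequently, uniformly on this range,
\begin{equation}\label{hess}
\dd^2\psi\ge\beta_1\Theta\,\nabla\rho\otimes\nabla\rho-o(1)\Theta\,\mathrm{Id},\qquad|\dd^4\psi|\lesssim\Theta/\rho .
\end{equation}

Put $b=G\nabla\psi$ and $m=\tr(G\dd^2\psi)=\dv b+O(\ep)$. Then
\begin{gather*}
e^\psi(\dv G\nabla+\tau^2)e^{-\psi}=S+S'+O(\ep),\\
S=\dv G\nabla+b\cdot\nabla\psi+\tau^2,\qquad S'=-2b\cdot\nabla-m .
\end{gather*}
Let $w\in H^2$ have compact support in $R_0\le\rho\le2Y$, where $R_0\ge1$. Integration by parts gives
\begin{align*}
\Re\langle Sw,S'w\rangle={}&2\int\dd^2\psi(G\nabla w,G\nabla\bar w)+2\int\dd^2\psi(b,b)|w|^2\\
&+\tfrac12\int G\nabla m\cdot\nabla|w|^2+O(\ep)\|w\|_{H^1}^2 .
\end{align*}
In the third integral write $\dd_jm=\tr(G\dd^2\dd_j\psi)+O(\ep)$ and integrate the main part by parts again. Up to the same error, this integral is $O(\int|\dd^4\psi||w|^2)$. Since $|b\cdot\nabla\rho|\ge c\beta_1$, \eqref{hess} shows that for $R_0$ large, depending on $\beta$,
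\[
\Re\langle Sw,S'w\rangle\ge c_\beta\int\Theta|w|^2-o(1)\int\Theta|\nabla w|^2 .
\]
Pairing $Sw$ with $\Theta w$ and using $|\nabla\Theta|\lesssim\Theta\lesssim1$, we get $\int\Theta|\nabla w|^2\lesssim\|Sw\|^2+\int\Theta|w|^2$. As $\|(S+S')w\|^2\ge\|Sw\|^2+2\Re\langle Sw,S'w\rangle$, it follows that
\[
\int\Theta(|w|^2+|\nabla w|^2)\lesssim\|e^\psi(\dv G\nabla+\tau^2)e^{-\psi}w\|^2 .
\]

Take for $w$ the product of $e^\psi v$ with a cut-off in $\rho$ equal to $1$ on $[R_0+1,Y]$; it is in $H^2$ by interior regularity. On the left, $\Theta e^{2\psi}\gtrsim e^{-7\beta_1\rho}\ge e^{-\beta r}$. The commutator term near $R_0$, and the missing region $\rho<R_0+1$, are bounded by $\int_{r<R}|v|^2+\|f\|^2$ for a suitable $R$, by Caccioppoli's inequality in $H^1_0$. For $\rho\ge Y$ both $e^{2\psi}$ and $e^{-\beta r}$ are $O(\ep)$, and $\|\nabla v\|\lesssim\|v\|+\|f\|$. This accounts for all remaining terms.
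\end{proof}

\begin{proposition}\label{layer}
If $\theta_0$ has compact support, then for every $\beta>0$
\[
\int e^{-\beta y}(|Z|^2+|\mathcal DZ|^2)\,dt\,dx'\,dy\le C_\beta\quad\text{for small }\ep .
\]
\end{proposition}

\begin{proof}
We may assume $\beta\le1$. Since $|\theta_0|$ is dominated by the modulus of a Schwartz function with compactly supported Fourier transform, it suffices to treat such a function instead. Then $\theta z$ has its spectrum in a fixed interval $|\tau|\le\tau_0$. Let $K_\ep^2$ be one plus the integral to be estimated. Take the Fourier transform in $t$, apply Lemma \ref{carl}, integrate in $\tau$ and divide by $\ep$. This gives
\[
K_\ep\lesssim1+\|Z\|_{L^2(y<R)} .
\]
Let $q=q_0(x')\kappa(|(\tau,\xi')|/M)$, with $q_0=1$ on the support of $Z$. For large $M$, the norm of $(1-\Op(q))Z$ in $L^2(y<R)$ is at most $CK_\ep/M$. By Lemma \ref{profile} and dominated convergence in $y$, the norm of $\Op(q)Z$ is at most $C_M+o(K_\ep)$. Fixing $M$ large, we obtain $K_\ep\lesssim1$.
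\end{proof}

\subsection{A multiplier inequality for the Neumann condition}\label{neu}

In this subsection (HN) is assumed. In a small chart we take $(x',r)$ as coordinates. This change is $C^2$ with Jacobian one, and it transports $\mu$ by its cotangent lift. We keep the names $x$ and $G$. Thus $\Omega=\{r=x_n>0\}$, $N=(0,\dots,0,1)$, and $G$ is $C^1$. By elliptic regularity, $\ep^2\dd^2z$ is bounded in $L^2$, locally in time. Put $V=GN$ and $\varpi=V\cdot\xi$, so that $H_pr=2\varpi$.

Let $\theta(t,x)$ be a cut-off supported in the chart. We consider either $v=\theta z$, or $v=\Op(q)\theta z$, where $q(t,x,\tau,\xi')\in C_c^\infty$ is a real tangential symbol and $\theta=1$ near its support. Write $v_\nu=\ep V\cdot\nabla v$. The commutators of $\Op(q)$ with $G$ and with $\ep\dd$ are $O(\ep)$. The traces of $\theta z$ and $\ep\nabla(\theta z)$ are $O(\ep^{-1/2})$. Hence
\begin{equation}\label{almost}
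\|\ep^2Pv\|\lesssim\ep,\qquad\|v_\nu\|_{L^2(r=0)}\lesssim\ep^{1/2},\qquad\|v\|_{L^2(r=0)}\lesssim\ep^{-1/2}.
\end{equation}
Let $\fq=H_p\varpi-p\dv V$. This is a real quadratic form in $(\tau,\xi)$ with continuous coefficients. We write $\fq[v]$ for the associated Hermitian form evaluated at $(i\ep\dd_tv,\ep D_xv)$.

\begin{lemma}\label{mult}
Let $\delta>0$, $\ep^{2/3}\le\ell\le1$, $E=e^{-r/\ell}$ and $\kappa_\delta=\kappa(r/\delta)$. With integrals over $r>0$,
\begin{align*}
\frac1\ell\int E\kappa_\delta|v_\nu|^2+\int(1-E)\kappa_\delta\,\fq[v]\le{}&C_0\frac{\ep^2}{\ell^3}\int E\kappa_\delta|v|^2+2\int|\kappa_\delta'||v_\nu|^2\\
&+C_q\|v_\nu\|_{L^2(r<\delta)}+C_{q,\delta}\,\ep/\ell ,
\end{align*}
where $C_0$ depends only on $G$.
\end{lemma}

\begin{proof}
For a smooth $f(r)$ with $f(0)=0$, integration by parts gives
\begin{align*}
\Re\int\ep^2Pv\,&(2fV\cdot\nabla\bar v+G_Nf'\bar v)=2\int f'|v_\nu|^2+\int f\,\fq[v]\\
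&+\ep\Re\int(G_Nf''v_\nu+f'G\nabla G_N\cdot\ep\nabla v)\bar v+\ep\Re\int_{r=0}G_Nf'v_\nu\bar v .
\end{align*}
Take $f=(1-E)\kappa_\delta$. Then $f'=\ell^{-1}E\kappa_\delta+(1-E)\kappa'_\delta$ and $f''=-\ell^{-2}E\kappa_\delta+O_\delta(1)$. By \eqref{almost}, the left side is at most $C_q\|v_\nu\|_{L^2(r<\delta)}+O(\ep/\ell)$. The boundary term and the term containing $\nabla G_N$ are $O(\ep/\ell)$. For the term containing $f''$ use $\ep\ell^{-2}G_N|v_\nu v|\le\ell^{-1}|v_\nu|^2+C_0\ep^2\ell^{-3}|v|^2$.
\end{proof}

Apply the lemma to $v=\theta z$, with $\delta$ so large that $\kappa_\delta=1$ on $\supp\theta$. We get
\begin{equation}\label{small}
\int E|v_\nu|^2\lesssim\ell\qquad(\ep^{2/3}\le\ell\le1).
\end{equation}
Integrating $\dv(EV|v|^2)$ with $\ell=\ep^{2/3}$ then gives $\|v\|^2_{L^2(r=0)}\lesssim\ell^{-1}+\ep^{-1}\ell^{1/2}\lesssim\ep^{-2/3}$. This is the trace bound of Tataru \cite{Ta}; a multiplier proof for eigenfunctions in smooth domains is given in \cite{BHT}.

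It follows that $\ep\nabla\ul v-\ul{\ep\nabla v}=\ep vN\delta_{r=0}$ is $O(\ep^{1/6})$ in the dual of $H^1_\ep(\R^{1+n})$. So the zero extension of $(z,\ep D_xz)$ has the matrix Wigner measure $(1,\xi)\otimes(1,\xi)\mu$. This extension is $\ep$-oscillatory (Section \ref{appcalc}), so tangential symbols may be used as test functions. We deduce three facts:
\begin{equation}\label{three}
p\mu=0,\qquad\varpi=0\ \ \mu\text{-a.e.\ on }\{r=0\},\qquad\int H_pq\,d\mu=0 .
\end{equation}
The first follows from the weak form of the problem, $\dd_t^2\ul z-\dv(G\ul{\nabla z})=0$ across the boundary. The second follows from \eqref{small}, letting $\ep\to0$ and then $\ell\to0$. For the third take $Q=\Op(q)\theta$. Both $Q$ and $Q^*$ preserve $H^1$ of the half-space, so $\fa(Qz,z)=\fa(z,Q^*z)=0$, and \eqref{comm2} remains valid on the half-space. By density, the third identity holds for all tangential $q\in C^1_c$.

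\section{Wigner measures and rays}\label{meas}

\subsection{The transport equation}

\begin{proposition}\label{transport}
Assume \textup{(HD)} or \textup{(HN)}. The measure $\mu$ of Section \ref{half} is carried by $\{h=\tau\}$. There is a Radon measure $\lambda\ge0$, carried by $\{x\in\dd\Omega,\ \tau\in\supp\chi,\ h\le\tau\}$, such that
\begin{equation}\label{T}
\int H_pa\,d\mu+\int\nu(x)\cdot\dd_\xi a\,d\lambda=0\quad\text{for all }a\in C^1_c(\R^{2n+2}).
\end{equation}
\end{proposition}

By \eqref{interior} and a partition of unity in $(t,x)$, it is enough to work in a chart and in a bounded time interval. There we shall obtain the equation in the form given to it in \cite{GL}:
\begin{equation}\label{GLeq}
\int H_pa\,d\mu+\int\frac{a(t,x,\tau,\xi^+)-a(t,x,\tau,\xi^-)}{G_N(\zeta_+-\zeta_-)}\,d\sigma(t,x',\tau,\xi')=0 .
\end{equation}
Here $\sigma\ge0$ is carried by the set where $\tau\in\supp\chi$ and the roots $\zeta_\pm$ are real. The quotient is the mean of $G_N^{-1}N\cdot\dd_\xi a$ over the segment $[\xi^-,\xi^+]$, on which $h\le\tau$. Hence \eqref{GLeq} implies \eqref{T}.

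\begin{proof}[Proof under \textup{(HD)}]
Let $a=\theta_2(t,x)b(\tau,\xi)$ be real, with $\theta_2\in C_c^\infty$ and
\[
b(\tau,\xi)=\int k(s,w)e^{i(w\cdot\xi-s\tau)}\,ds\,dw,\qquad k\in C_c^\infty .
\]
Define $Z$ with a compactly supported $\theta$, equal to $1$ near the supports of all the functions $\theta_2$ under consideration. Along a further subsequence, let $\sigma$ be a Wigner measure of $\tilde g$. It is carried by $\tau\in\supp\chi$, since the time spectrum of $g$ lies in that of $z$.

\emph{Step 1. The roots are real $\sigma$-almost everywhere.} By Proposition \ref{layer}, Lemma \ref{profile} applies with $K_\ep=1$. Therefore $\int|q\Gamma_y|^2d\sigma\le C_q\liminf\|Z(y)\|^2$. By Fatou's lemma,
\[
\iint e^{-\beta y}|q\Gamma_y|^2\,dy\,d\sigma<\infty\quad\text{for every }\beta>0 .
\]
Where the roots are not real, $|\Gamma_y|$ grows exponentially, so this set is $\sigma$-null. In particular $\sigma$ has compact support.

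\emph{Step 2. The boundary term.} At a boundary point,
\[
\Op(b)(\theta\ul z)=\int k\Big(s,w',y+\frac{\phi(x'+\ep w')-\phi(x')}\ep\Big)Z(t+\ep s,x'+\ep w',y)\,ds\,dw'\,dy .
\]
The difference quotient tends uniformly to $\nabla\phi(x')\cdot w'$, and $y$ stays bounded. By Proposition \ref{layer}, the right side equals $\int\Op(k_y)Z(y)\,dy+o(1)$ in $L^2(dt\,dx')$, where
\[
k_y(x',\tau,\xi')=\int k(s,w',y+\nabla\phi(x')\cdot w')e^{i(w'\cdot\xi'-s\tau)}\,ds\,dw' .
\]
For $Q=\Op(a)$, the same formula shows that $Q\ul z$ is bounded in $L^2(\R\times\dd\Omega)$, and that $Q^*\ul z-Q\ul z$ is $O(\ep)$ there. By \eqref{rellich}, $\fa(z,w)=-\ep\iint g\bar w\,dS\,dt$. The first limit in \eqref{comm} thus gives $\int pa\,d\mu=0$. As the functions $b$ are dense in the real Schwartz class, $p\mu=0$. The second limit gives
\[
\int H_pa\,d\mu=\lim2\Im\iint\bar g\,Q\ul z\,dS\,dt=\int\theta_2\;2\Im\Big(\int_0^\infty k_y\Gamma_y\,dy\Big)d\sigma .
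\]
In the last step we used Lemma \ref{profile}, after truncating $k_y$ to a large compact set. The truncation error is arbitrarily small, because $k_y$ is Schwartz in $(\tau,\xi')$ and $\sigma$ has compact support.

Finally, $k_{-y}=\overline{k_y}$ since $b$ is real. So for real $\zeta$,
\[
2\Re\int_0^\infty k_ye^{i\zeta y}dy=\int_\R k_ye^{i\zeta y}dy=b(\tau,(\xi',0)+\zeta N).
\]
Inserting the expression of $\Gamma_y$ yields \eqref{GLeq} for our $a$. Sums of such functions are dense in $C^1$ on compact sets, and $\mu$, $\sigma$ have bounded support in the frequency variables. Hence \eqref{GLeq} holds in general.
\end{proof}

\begin{proof}[Proof under \textup{(HN)}]
We use the coordinates of Section \ref{neu}. For tangential $b\in C^1_c$, \eqref{interior} applied to $(1-\kappa_\delta)b\varpi$ gives
\begin{equation}\label{Phi}
\Phi(b):=-\int_{r>0}H_p(b\varpi)\,d\mu=\lim_{\delta\to0}2\int|\kappa'_\delta|\,b\varpi^2\,d\mu .
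\end{equation}

\emph{Step 1. $H_p\varpi\le0$ holds $\mu$-almost everywhere on $\{r=0\}$.} Let $\fq_0(x,\tau,\xi')$ be the value of $\fq$ at the $\xi_n$ for which $\varpi=0$. It equals $H_p\varpi$ on $\{p=\varpi=0\}$. Fix $c_0>0$ and let $q$ be supported in $\{\fq_0>2c_0\}$. For $v=\Op(q)\theta z$ and $\ell=M\ep^{2/3}$, $M\ge1$, put
\[
J_1=\frac1\ell\int E\kappa_\delta|v_\nu|^2,\qquad J_2=\int(1-E)\kappa_\delta|v|^2,\qquad J_3=\int E\kappa_\delta|v|^2 .
\]
We have $|\fq[v]-\fq_0[v]|\lesssim|v_\nu||\ep\nabla_{t,x}v|$. On each slice $r=\text{const}$, the tangential calculus identifies $\int(\fq_0[v]-c_0|v|^2)$ with $\|\Op(q\sqrt{\fq_0-c_0})\theta z\|^2$, up to $o(1)\|\theta z\|^2$ uniformly in $r$. Thus
\[
\int(1-E)\kappa_\delta\,\fq[v]\ge c_0J_2-C_q\|v_\nu\|_{L^2(r<\delta)}-o(1).
\]
Next, $\dv(rE\kappa_\delta V|v|^2)$ has integral zero, and $(r/\ell)^jE\lesssim1-E$ for $j=1,2$. Hence
\[
J_3\le CJ_2+C\ep^{-1}\ell^{3/2}(J_1J_2)^{1/2}+o(1)\le C'M^{3/2}(J_1+J_2)+o(1).
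\]
The first term on the right in Lemma \ref{mult} is $C_0M^{-3}J_3$. It is absorbed by $J_1+c_0J_2$ once $M$ is fixed large enough, and what remains controls $J_2+J_3=\int\kappa_\delta|v|^2$. Let $\ep\to0$ and then $\delta\to0$. The terms $\|v_\nu\|_{L^2(r<\delta)}$ disappear by \eqref{three}, and \eqref{Phi} gives
\[
c\int_{r=0}q^2\,d\mu\le\Phi(q^2),
\]
with $c>0$ independent of $q$. By density this holds for $q\in C^1_c$ with the same support condition.

The function $\mathfrak d=\varpi^2-G_Np$ is $C^1$, does not depend on $\xi_n$, and equals $\varpi^2$ on $\supp\mu$. Replace $q$ by $q\kappa(|\mathfrak d|/\eta^2)$ and let $\eta\to0$. The left side does not change, by \eqref{three}. The derivative of $s\mapsto s\kappa(s^2/\eta^2)^2$ tends boundedly to $\mathbf 1_{s=0}$. So the right side tends to $-\int_{r>0,\,\varpi=0}q^2\fq_0\,d\mu\le0$. Therefore $\int_{r=0}q^2d\mu=0$, and the claim follows since $c_0$ is arbitrary.

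\emph{Step 2. The boundary measure.} If $b\ge0$ on $\supp\mu$, then by Step 1, \eqref{three} and \eqref{Phi},
\[
-\int H_p(b\varpi)\,d\mu=\Phi(b)-\int_{r=0}bH_p\varpi\,d\mu\ge0 .
\]
This functional of $b$ is therefore a measure $\sigma\ge0$ carried by the projection of $\supp\mu$. By \eqref{interior} it is carried by $r=0$. Let $a$ be a polynomial in $\xi_n$ with tangential $C_c^\infty$ coefficients. Division by $p$ gives $a=b_0+b_1\varpi+b_2p$, where all $b_j$ are $C^1$ and $b_0,b_1$ are tangential. By \eqref{three}, $\int H_pa\,d\mu=-\int b_1\,d\sigma$. On $r=0$, $b_1$ is the quotient in \eqref{GLeq}. We conclude by density.
\end{proof}

\subsection{Superposition of rays}

\begin{proposition}\label{super}
Let $\Omega$ be any bounded $C^1$ domain and $J\subset(0,\infty)$ a compact set. Let $\mu,\lambda\ge0$ be Radon measures satisfying \eqref{T}, carried by $\{x\in\overline\Omega,\ h=\tau\in J\}$ and $\{x\in\dd\Omega,\ h\le\tau\in J\}$ respectively. Then there is a finite measure $\Pi\ge0$ on the set of rays such that
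\[
\mathbf 1_{t\in I}\,\mu=\iint_I\delta_{(t,x(t),\tau_\gamma,\xi(t))}\,dt\,d\Pi(\gamma).
\]
\end{proposition}

The idea is to let a reflected ray travel from $\xi^-$ to $\xi^+$ along the segment between them, while time stands still. Then \eqref{T} says that a vector measure is divergence free. We use the following result of Smirnov \cite[Theorem C]{Sm}; see also \cite{PS}.

\begin{quote}
Let $\mathcal S$ be a finite $\R^d$-valued measure on $\R^d$ whose divergence is a finite measure. Assume that no nonzero measure $f\mathcal S$ with $0\le f\le1$ is divergence free. Then there is a finite measure $\eta\ge0$ on Lipschitz curves $c:[0,1]\to\R^d$ such that
\[
\mathcal S=\int c_\#(c'ds)\,d\eta,\qquad|\mathcal S|=\int c_\#(|c'|ds)\,d\eta ,
\]
and the images of $\eta$ by $c\mapsto c(0)$ and $c\mapsto c(1)$ are the positive and the negative part of $\dv\mathcal S$.
\end{quote}

\begin{proof}[Proof of Proposition \ref{super}]
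On $\{h=\tau\}$ we have $H_p=2\tau X$, where $X=\dd_t+\dd_\xi h\cdot\dd_x-\dd_xh\cdot\dd_\xi$. Apply \eqref{T} to $a/2\tau$ and rename $\lambda/2\tau$ as $\lambda$. Then $X\mu+(\nu\cdot\dd_\xi)\lambda$ is divergence free in $\R^{2n+2}$. Take $\theta\in C_c^\infty(\R)$ equal to $1$ on $I$ and monotone on each side of $I$, and set
\[
\mathcal S=\theta(t)\big(X\mu+(\nu\cdot\dd_\xi)\lambda\big),\qquad\text{so that}\quad\dv\mathcal S=\theta'(t)\mu .
\]
Since $X$ is bounded and has $t$-component $1$, $|\mathcal S|$ is comparable to $\theta(\mu+\lambda)$. Write $\theta\mu=\alpha_1|\mathcal S|$ and $\theta\lambda=\alpha_2|\mathcal S|$, with bounded Borel densities vanishing outside the two sets in the statement.

Suppose that $f\mathcal S$ is divergence free, with $0\le f\le1$. Testing with the function $t$ gives $f\theta\mu=0$. Testing then with $V(x)\cdot\xi$, where $V$ is smooth and $V\cdot\nu>0$, gives $f\theta\lambda=0$. So Smirnov's theorem applies.

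Its two identities force almost every curve to lie in $\supp\mathcal S$ and to follow the direction of $\mathcal S$. In terms of arc length $s$,
\[
c'=\alpha_1(c)X(c)+\alpha_2(c)\,\nu\cdot\dd_\xi\quad\text{for a.e. }s .
\]
Along such a curve $\tau$ is constant. The coordinate $t$ is nondecreasing, starts below $-T$ and ends above $T$. For $t\in I$, let $s(t)$ be the last parameter at which this coordinate equals $t$, and let $\gamma(t)$ be the $(x,\xi)$ part of $c(s(t))$. Then $\gamma$ is right-continuous.

The map $s\mapsto t$ sends $\alpha_1ds$ to $dt$. Over $I$ it sends $\alpha_2ds$ to a finite measure $\Lambda\ge0$. All but countably many of its fibres are points, and $x$ is constant on each fibre. Hence $\Lambda$ is carried by the times when $x(t)\in\dd\Omega$, and integrating $c'$ from $s(t_0)$ to $s(t)$ gives the equations of Definition \ref{ray}. Moreover $h(\gamma(t))=\tau$ for almost every $t$, and so for all $t$ by right-continuity. Thus $\gamma$ is a ray.

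Let $\Pi$ be the image of $\eta$ by $c\mapsto\gamma$. The formula for $|\mathcal S|$, multiplied by $\alpha_1\mathbf 1_{t\in I}$, is the required one.
\end{proof}

\subsection{Proof of the main Theorem}

Since $z^-(-t)=e^{-it\sqrt A}z^-(0)$, it suffices to construct $\Pi^+$. Choose a subsequence along which $\ul z^+$ has a space-time Wigner measure $\mu^+$. As $\chi(\ep\sqrt A)z^+=\chi(i\ep\dd_t)z^+$, this function has the measure $\chi(\tau)^2\mu^+$.

Take a locally finite partition $\sum\chi_k^2=1$ on $(0,\infty)$, with real $\chi_k\in C_c^\infty$. Apply Propositions \ref{transport} and \ref{super} to each $\chi_k^2\mu^+$ and add the resulting measures. We obtain a measure $\Pi^+$ which represents $\mu^+$ on $\{t\in I,\ \tau>0\}$, and whose mass is at most $\limsup\|z^+(0)\|^2$. Assertion (ii) follows by integration in $\tau$.

Let $z=\chi(\ep\sqrt A)z^+$ and $a\in C_c^\infty(\Omega\times\R^n)$. Put $Q=\theta\Op(a)\theta$, where $\theta\in C_c^\infty(\Omega)$ equals $1$ near the support of $a$. The commutator $[\ep^2A,Q]$ is $O(\ep)$ as a form on $\mathcal V$ with the norm of $H^1_\ep$. Hence $[Q,\mathcal R]=O(\ep)$ on $L^2$, where $\mathcal R=(1+\ep^2A)^{-1}$. By Fourier inversion, $[Q,F(\mathcal R)]=O(\ep)$ for $F\in C_c^\infty(\R)$. For a suitable real $F$ we have $i\ep\dd_tz=F(\mathcal R)z$. So the functions $t\mapsto\langle Qz(t),z(t)\rangle$ are uniformly Lipschitz.

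By (ii), they converge as distributions to $\int\chi(\tau_\gamma)^2a(\gamma(t))\,d\Pi^+$. This limit is continuous in $t$, because rays jump only over $\dd\Omega$. The convergence therefore holds at every $t\in I$:
\begin{equation}\label{each}
w[\chi(\ep\sqrt A)z^+(t)]=(e_t)_\#\big(\chi(\tau_\gamma)^2\Pi^+\big)\quad\text{in }\Omega\times\R^n .
\end{equation}
By Lemma \ref{func}, the left side is $\chi(h)^2w[z^+(t)]$ where $\xi\ne0$. This proves the first formula in (i). The same lemma gives $\tr w[G^{1/2}\nabla u]=w[\sqrt Au]$ there, and the second formula follows from the parallelogram identity.

For (iii), note that $\dd_tu=z^++z^-$ and that $z^-$ has no positive frequency $\tau$. Thus
\[
\chi(\ep\sqrt A)z^+(0)=\big(\chi(i\ep\dd_t)\dd_tu\big)(0)=\int k(s)\,\dd_tu(\ep s)\,ds,
\]
with $k$ Schwartz. By finite speed of propagation, this tends to zero in $L^2$ outside a fixed compact subset of $\Omega$. It is also bounded in $H^1_\ep$. Its squared norm therefore tends to the total mass of \eqref{each} at $t=0$, which is $\int_{x(0)\in\Omega}\chi^2d\Pi^+$. On the other hand, (ii) and conservation of the norm show that $\int\chi^2d\Pi^+$ is at most this limit. As $\chi$ is arbitrary, $x(0)\in\Omega$ almost everywhere. So $(e_0)_\#\Pi^+$ is the restriction of $w[z^+(0)]$ to $\Omega\times(\R^n\setminus0)$. Under the uniqueness assumption $e_t=\varphi^t\circ e_0$ almost everywhere, and (i) becomes \eqref{flow}. \qed

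\subsection{Proof of Theorem \ref{counter}}

We corrugate short arcs of the unit circle with a period of half a wavelength, so that whispering gallery waves running in opposite directions are coupled. Placing resonant oscillations on disjoint intervals which accumulate at a point is borrowed from the work of Castro and Zuazua on rough coefficients \cite{CZ}. For localization of Neumann eigenfunctions near much rougher boundaries, see \cite{JS}.

Use polar coordinates $(1-s,\vartheta)$, so that $\Delta=\dd_s^2-(1-s)^{-1}\dd_s+(1-s)^{-2}\dd_\vartheta^2$. For an integer $m\to\infty$ put
\[
\delta=m^{-2/3}\log m,\qquad k=(2m^2)^{1/3},\qquad\phi_m(\vartheta)=\frac\delta m\cos2m\vartheta .
\]
Let $b_0>0$ be the first zero of $\Ai'(-b)$. The function $\Ai'(-b)/\Ai(-b)$ has derivative $b_0$ at $b_0$. It therefore takes the small values $\pm\delta m/k$ at points $b_\pm\to b_0$, with $b_+-b_-\sim2\delta m/(kb_0)$. Set
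\[
f_\pm(s)=\frac{\Ai(ks-b_\pm)}{\Ai(-b_\pm)},\qquad\lambda_\pm=(m^2+k^2b_\pm)^{1/2}.
\]
Then $f_\pm(0)=1$, $f'_\pm(0)=\pm\delta m$ and $f_\pm''=(2m^2s-k^2b_\pm)f_\pm$. The gap $\lambda_+^2-\lambda_-^2$ is comparable to $m\log m$. Define
\begin{align*}
U_+&=f_+(s)\cos m\vartheta+\tfrac\delta{\sqrt8}e^{-\sqrt8ms}\cos3m\vartheta,\\
U_-&=f_-(s)\sin m\vartheta+\tfrac\delta{\sqrt8}e^{-\sqrt8ms}\sin3m\vartheta .
\end{align*}
In $L^2(\phi_m<s<1/2)$ the first terms have size $m^{-1/3}$ and the second terms have size $\delta m^{-1/2}$. The operator $\Delta+\lambda_\pm^2$ multiplies these sizes by $O(m^{2/3})$ and $O(m^{4/3})$ respectively. Also $\|f_+-f_-\|=o(m^{-1/3})$. Hence, in this space,
\begin{equation}\label{inner}
(\Delta+\lambda_\pm^2)U_\pm=O(m^{1/3}),\qquad(1-s)^{-2}\dd_\vartheta U_++mU_-=o(m^{2/3}).
\end{equation}

On the curve $s=\phi_m$, the normal derivative is a bounded multiple of $\dd_s-(1-s)^{-2}\phi_m'\dd_\vartheta$. Up to $O(\delta^2m+\delta m^{1/3})=o(1)$, both $\dd_sU_+$ and $\phi'_m\dd_\vartheta U_+$ equal $\delta m(\cos m\vartheta-\cos3m\vartheta)$ there. Likewise both $\dd_sU_-$ and $\phi'_m\dd_\vartheta U_-$ equal $-\delta m(\sin m\vartheta+\sin3m\vartheta)$. So $\dd_\nu U_\pm=o(1)$ uniformly.

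Fix a nonzero smooth function $\psi(\vartheta)$ supported in a short arc, and put
\[
U=\kappa(2s)(\psi U_++c_m\psi'U_-),\qquad c_m=\frac{2m}{\lambda_+^2-\lambda_-^2}\to0 .
\]
Its norm is comparable to $m^{-1/3}$, and $\dd_\nu U=o(1)$. By \eqref{inner},
\[
(\Delta+\lambda_+^2)U=2\kappa(2s)\psi'\big((1-s)^{-2}\dd_\vartheta U_++mU_-\big)+o(m^{2/3})=o(m^{2/3}).
\]
Let $\Omega=\{s>\phi(\vartheta)\}$ be any domain with $\|\phi\|_{C^1}\le1/8$ and $\phi=\phi_m$ near $\supp\psi$. We have the trace inequality $\|w\|_{L^2(\dd\Omega)}\le Cm^{1/2}(\|w\|+\|\nabla w\|/m)$. Green's formula then gives, uniformly in $\phi$,
\[
\big|\langle\nabla U,\nabla w\rangle-\lambda_+^2\langle U,w\rangle\big|\le o(m^{2/3})(\|w\|+\|\nabla w\|/m)\quad\text{for }w\in H^1(\Omega).
\]
This says that $(1+A/\lambda_+^2)^{-1/2}(A-\lambda_+^2)U=o(m^{2/3})$. By the spectral theorem,
\begin{equation}\label{quasi}
\|(\sqrt A-\lambda_+)U\|=o(1)\|U\| .
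\end{equation}

Now take nonzero $\psi_j,\tilde\psi_j\in C_c^\infty(2^{-j-1},2^{-j})$, with $\tilde\psi_j=1$ near $\supp\psi_j$, and exponents $\alpha_j\uparrow2/3$. Choose $m_j\uparrow\infty$ so large that $\tilde\psi_j\phi_{m_j}$ has norm at most $2^{-j-3}$ in $C^{1,\alpha_j}$, and that the factor $o(1)$ in \eqref{quasi} for $\psi_j$ is at most $1/j$. The function $\phi=\sum_{j\ge1}\tilde\psi_j\phi_{m_j}$ defines a domain with the stated regularity, where $x_0=(1,0)$.

Let $U_j$ be the corresponding normalized functions and $\lambda_j$ their frequencies. Take $\ep_j=1/\lambda_j$ and the data $(0,U_j)$. By \eqref{quasi}, the solution differs from $\lambda_j^{-1}\sin(\lambda_jt)U_j$ by $o(1)$ in energy, uniformly for bounded $t$. The supports of the $U_j$ shrink to $x_0$, which proves the concentration.

If $\chi(1)=1$, then $\chi(\ep_j\sqrt A)z^+(t)=\frac12e^{-i\lambda_jt}U_j+o(1)$. The $U_j$ are bounded in $H^1_{\ep_j}$, so any Wigner measure of this sequence is nonzero and carried by $\{x=x_0\}$. Assertion (ii) would thus require a ray with $x(t)=x_0$ for almost every $t$. This is impossible, since $|\dot x|=1$. \qed

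\section{Appendix}

\subsection{Rays and generalized bicharacteristics}\label{appray}

Let a ray be on $\dd\Omega$ at time $t_0$. Since it stays in $\overline\Omega$, we have $\nu\cdot G\xi(t_0^-)\le0\le\nu\cdot G\xi(t_0)$. If $\Lambda(\{t_0\})>0$, conservation of $h$ makes these two numbers opposite and nonzero. The reflection is then specular, and $t_0$ is isolated among the boundary times. Otherwise both numbers vanish, and we call $t_0$ glancing. In particular, if $G\in C^2$, a broken bicharacteristic with finitely many reflections, all transversal, is the only ray through its initial point.

Suppose now that $\dd\Omega$ is $C^2$, and use the coordinates of Section \ref{neu}. Along a ray, $\Lambda$ acts only on $\xi_n$. We have $\dot r=\varpi/\tau$, and $\ddot r$ is the sum of $F=H_p\varpi/2\tau^2$ and a positive multiple of $\Lambda$. Jumps preserve $|\dot r|$, and the nonatomic part of $\Lambda$ is carried by $\{\dot r=0\}$. Hence $\frac d{dt}\dot r^2=2F\dot r$.

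At a glancing time $t_0$ the function $F$ is continuous; let $F_0=F(t_0)$. If $F_0>0$, then $r$ is strictly convex near $t_0$, so $\Lambda=0$ there and the ray is a bicharacteristic. If $F_0\le0$, the nonnegative quantity $e=\dot r^2/2-F_0r$ satisfies $\dot e=(F-F_0)\dot r=o(1)\sqrt e$ as $t\to t_0$. Therefore $\varpi=o(t-t_0)$. The ray is then differentiable at $t_0$, and its derivative is the gliding field. These are the properties which define generalized bicharacteristics in \cite{MS,BDL2}.

\subsection{An almost concave regularized distance}

We use the construction of Lieberman \cite{Li}.

\begin{lemma}\label{dist}
Assume \textup{(HD)}. Over a compact part of a chart, and for small $r>0$, there is a smooth function $\rho$ with $|r-\rho|\le\rho/2$, $|\nabla\rho|\ge2/3$, $|\dd^k\rho|\le C_k\rho^{1-k}$ for $k\ge1$, and $\dd^2\rho\le C\rho^{-1}\omega(8\rho)\,\mathrm{Id}$.
\end{lemma}

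\begin{proof}
Let $\eta$ be a smooth probability density supported in the unit ball, and for $s>0$ put $F(x',s)=s+\int\phi(x'+sw)\eta(w)\,dw$. Then $|\dd_sF-1|\le1/2$ and $|\dd^kF|\le C_ks^{1-k}$. The equation $F(x',\rho)=x_n$ defines $\rho$ and yields the first three bounds.

Fix $(x',s)$. Let $\phi_0$ be the supremum of the affine functions tangent to $\phi$ at points of the ball $B(x',2s)$. It is convex, and (HD) gives $0\le\phi_0-\phi\le8s\,\omega(8s)$ on this ball. The contribution of $\phi_0$ to $F$ is jointly convex in $(x',s)$. That of $\phi-\phi_0$ has second derivatives $O(\omega(8s)/s)$ at the given point. Thus $\dd^2F\ge-Cs^{-1}\omega(8s)\,\mathrm{Id}$.

Differentiating $F(x',\rho)=x_n$ twice in a direction $e=(e',e_n)$ gives $\dd_sF\,\dd_e^2\rho=-\dd^2F(\tilde e,\tilde e)$, with $\tilde e=(e',\dd_e\rho)$. This proves the last bound.
\end{proof}

\subsection{Results related to semiclassical operators}\label{appcalc}

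Our symbols are bounded, uniformly continuous functions of $x\in\R^d$ with values in the Schwartz class in $\xi$. If $b(x,\xi)=\int k(x,w)e^{iw\cdot\xi}dw$, then
\[
\Op(b)v(x)=\int k(x,w)v(x+\ep w)\,dw,\qquad\|\Op(b)\|\le\int\sup_x|k(x,w)|\,dw .
\]
We have $\Op(b)\ep D=\Op(\xi b)$. Dominated convergence in the norm bound gives the standard rules
\begin{equation}\label{calc}
\begin{gathered}
\Op(b)\Op(b')=\Op(bb')+o(1),\qquad\Op(b)^*=\Op(\bar b)+o(1),\\
[\Op(b),m]=o(1),\qquad[\Op(b),m]=-i\ep\Op(\dd_\xi b\cdot\nabla m)+o(\ep).
\end{gathered}
\end{equation}
The third rule holds if $m(x)$ is bounded and uniformly continuous, and the fourth if $\nabla m$ is too. If $v$ has the Wigner measure $w[v]$ and $b$ is compactly supported in $x$, then $\langle\Op(b)v,v\rangle\to\int b\,dw[v]$. It follows that $\limsup\|\Op(b)\|\le\sup|b|$ for such $b$.

If $v$ is bounded in $H^1_\ep(\Omega)$, the trace inequality gives $\|\ul v(\cdot+\ep w)-\ul v\|\lesssim|w|^{1/2}$ for $|w|\le1$. Hence $\ul v$ is $\ep$-oscillatory: none of its mass escapes to $|\xi|=\infty$.

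In the last lemma, $\Op(b)$ is understood to be composed on the right with a cut-off in $C_c^\infty(\Omega)$ equal to $1$ near the support of $b$.

\begin{lemma}\label{func}
Let $b$ have compact support in $\Omega\times(\R^n\setminus0)$. If $F$ is continuous on $[0,\infty]$ and smooth on $(0,\infty)$, then $\Op(b)F(\ep\sqrt A)=\Op(bF(h))+o(1)$ in operator norm. If $u$ is bounded in $\mathcal V$, then
\[
\Op(b)\nabla u=\Op(ib\xi/h)\sqrt Au+o(1)\quad\text{in }L^2 .
\]
\end{lemma}

\begin{proof}
For $v\in\mathcal V$, \eqref{calc} gives
\begin{equation}\label{ell}
\Op(b)(1+\ep^2A)v=\Op(b(1+h^2))v+o(1)\|v\|_{H^1_\ep}.
\end{equation}
This proves the first claim for $F(s)=(1+s^2)^{-1}$. It follows for polynomials in this function, and then for all $F$ by the Weierstrass theorem.

Apply \eqref{ell} and the first claim to $v=\ep\sqrt A(1+\ep^2A)^{-1}\sqrt Au$, which is bounded in $H^1_\ep$. We get $\Op(b)\ep Au=\Op(bh)\sqrt Au+o(1)$. The left side also equals $-i\Op(bG\xi)\cdot\nabla u+o(1)$. Finally $\Op(b\xi_j)\dd_ku=\Op(b\xi_k)\dd_ju+o(1)$, so that $\Op(b)\dd_ju=\Op(b\xi_jh^{-2}G\xi)\cdot\nabla u+o(1)$. These relations give the second claim.
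\end{proof}

\end{document}
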